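\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{amsmath}

\title[A Lee--Yang theorem for multiplicative chaos]{A Lee--Yang theorem and sharp small deviations for free field multiplicative chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{abstract}
Let $M$ be the multiplicative chaos of the Gaussian free field in a planar domain, subcritical or critical, or a lognormal Mandelbrot cascade. We prove the Lee--Yang type inequality
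$$
\big|\E e^{-\int z \d M}\big| \geq \E e^{-\int |z| \d M} \qquad (\Re z \geq 0)
$$
for complex functions $z$, and we show that the mass $Y$ of any set is a generalized gamma convolution:
$$
\E e^{-tY} = \exp\Big(-\int_0^\infty \log(1+t/\lambda)\, U(\mathrm{d}\lambda)\Big)
$$
for a positive measure $U$ whose distribution function increases with the set. In particular, Liouville quantum gravity areas are infinitely divisible and unimodal. As an application we express $\Prob(Y \leq x)$ and the density of $Y$, up to a factor tending to $1$ as $x \to 0$, through the Laplace transform on the real axis. Fractal base measures are allowed.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a logarithmically correlated Gaussian field, $\sigma$ a finite measure and $\gamma>0$. Kahane's multiplicative chaos \cite{ka85} is the random measure formally given by
\begin{equation}\label{eq:chaos}
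M(\mathrm{d}x) = e^{\gamma X(x) - \frac{\gamma^2}{2}\E X(x)^2}\,\sigma(\mathrm{d}x).
\end{equation}
A lognormal Mandelbrot cascade is the same construction on a tree. We are interested in the law of the mass $Y=M(A)$ of a fixed set, and especially in $\Prob(Y \leq x)$ for small $x$.

For cascades, negative moments were studied by Molchan \cite{mo96} and Liu \cite{li01}. Nikula \cite{ni13} proved that
$$
\lim_{x \to 0}\frac{\log\log 1/\Prob(Y \leq x)}{\log\log 1/x} = 2
$$
for lognormal cascades and for a $\star$-scale invariant chaos on the line. Later work treats the planar free field with a fractal base measure \cite{ghss18}, the exactly logarithmic kernel on a ball \cite{tawi24}, and fields with zero average, for which the tail is much thinner \cite{lrv22,bow24,hoze24}. These results concern the logarithm of the probability. Finer information is available in a few integrable cases, such as the circle \cite{re20} and the interval \cite{rezh20}, where the law predicted by Ostrovsky \cite{os09} has been confirmed. Those formulas are tied to special domains and base measures.

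We show that the law of $Y$ has a rigid analytic structure for every domain, base measure and $\gamma$, provided that $X$ is a free field. In what follows $M(f)=\int f \d M$.

\begin{defn}
A \emph{discrete free field} is a Gaussian vector $(x_1,\dots,x_k)$ with density proportional to
$$
\exp\Big(-\frac12\sum_{0 \leq i<j \leq k} c_{ij}(x_i-x_j)^2\Big), \qquad x_0=0,
$$
where $c_{ij} \geq 0$ and the edges with $c_{ij}>0$ form a connected graph on $\{0,\dots,k\}$.

A finite random measure $M$ on a compact metric space $T$ is a \emph{free field chaos} if it is a limit in law, for the weak topology, of measures $\sum_i e^{x_i}\sigma_i$, where $x$ is a discrete free field and the $\sigma_i$ are deterministic finite measures on $T$.
\end{defn}

Section \ref{se:applications} shows that this class contains the lognormal cascades, the chaos of the planar Dirichlet free field on regular or fractal sets, the critical Liouville measure, and a $\star$-scale invariant chaos on the line.

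A \emph{complete Bernstein function} is a function of the form
\begin{equation}\label{eq:cbf}
F(t) = b + at + \int_{]0,\infty[} \frac{t}{t+\lambda}\,\rho(\mathrm{d}\lambda), \qquad t>0,
\end{equation}
with $a,b \geq 0$ and a positive measure $\rho$ for which the integral converges. Our main result is the following.

\begin{thm}\label{thm:main}
Let $M$ be a free field chaos. All functions below are bounded and Borel on $T$.
\begin{enumerate}
\item[(a)] If $z$ is complex valued and $\Re z \geq 0$, then
$$
\big|\E e^{-M(z)}\big| \geq \E e^{-M(|z|)} > 0 .
$$
\item[(b)] If $f_0 \geq 0$ and $0 \leq f \leq g$, then
$$
t \mapsto \log \frac{\E e^{-M(f_0+tf)}}{\E e^{-M(f_0+tg)}}
$$
is a complete Bernstein function.
\item[(c)] For every $f \geq 0$ there are $a_f \geq 0$ and a positive measure $U_f$ on $]0,\infty[$ such that
\begin{equation}\label{eq:thorin}
-\log \E e^{-tM(f)} = a_f t + \int \log(1+t/\lambda)\,U_f(\mathrm{d}\lambda), \qquad t \geq 0.
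\end{equation}
If $f \leq g$, then $N_f(\lambda):=U_f(]0,\lambda]) \leq N_g(\lambda)$ for all $\lambda$, and $M(g)$ has the law of $M(f)$ plus an independent nonnegative infinitely divisible variable.
\end{enumerate}
\end{thm}

\noindent\emph{Remarks.} Laws of the form \eqref{eq:thorin} are the \emph{generalized gamma convolutions} of Thorin \cite{th77}; see \cite{bo92}. They are infinitely divisible and self-decomposable, hence unimodal \cite{ya78}. Their Laplace transforms extend to $\C \setminus\, ]-\infty,0]$ without zeros. For the planar free field, (a) says that the partition function of Liouville theory with Dirichlet boundary conditions does not vanish for any position dependent cosmological constant with nonnegative real part. By (c), if $A \subset B$ then $M(A)$ is a convolution factor of $M(B)$, although $M(A)$ and $M(B \setminus A)$ are dependent. The free field hypothesis is natural: among Gaussian vectors, (b) characterizes the discrete free fields (Proposition \ref{prop:converse}).

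\vspace{0.3cm}

Formula \eqref{eq:thorin} controls the Laplace transform in the complex plane by its values on the real axis. This allows us to pass from the logarithm of a small deviation probability to the probability itself.

\begin{thm}\label{thm:small}
Let $M$ be a free field chaos and $Y=M(f)$ with $f \geq 0$ bounded. Suppose that $0<\Prob(Y \leq x)<1$ for all small $x>0$. Put $\psi(t)=-\log \E e^{-tY}$ and $V(t)=-t^2\psi''(t)$. Then $Y$ has a smooth unimodal density $p$, and $V(t)$ increases to $\infty$. If $t=t(x)$ solves $\psi'(t)=x$, then as $x \to 0$
\begin{align*}
\Prob(Y \leq x) &= \frac{e^{tx-\psi(t)}}{\sqrt{2\pi V(t)}}\Big(1+O\big(1/V(t)\big)\Big), \\
p(x) &= \frac{t\,e^{tx-\psi(t)}}{\sqrt{2\pi V(t)}}\Big(1+O\big(1/V(t)\big)\Big),
\end{align*}
with absolute implied constants. If $\psi(t)=O(\log^2 t)$ as $t \to \infty$, the relative errors are $O(1/\log(1/x))$.
\end{thm}

By a theorem of Kwa\'snicki \cite{kw20}, the density is even bell-shaped: its $n$-th derivative changes sign exactly $n$ times. In Theorem \ref{thm:constant} we also find the leading order of $\psi$, $V$ and $N_f$ in terms of a capacity. We have no closed formula for $U_f$, and we do not prove Theorem \ref{thm:main} for general logarithmically correlated fields.

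\vspace{0.3cm}

The proof of Theorem \ref{thm:main} combines two known devices. The first is to write a product of two Laplace transforms in the sum and difference of two copies of the field, as in Ginibre's correlation inequalities and in Bondesson's theory of hyperbolically completely monotone functions \cite{bo92}. The second is the change of variables that Sabot, Tarr\`es and Zeng \cite{stz17} found for the vertex reinforced jump process; see also \cite{lewe20}.

The closest earlier results belong to the theory of infinite divisibility. Thorin \cite{th77} treated a single lognormal variable. Bondesson \cite{bo15} proved that generalized gamma convolutions are closed under independent products, from which \eqref{eq:thorin} follows for a cascade. He also introduced a multivariate version of hyperbolic complete monotonicity, studied further by Sj\"odin \cite{sj}, whose closure properties are close in spirit to Section \ref{se:main} and may give another route to \eqref{eq:thorin} for finite sums. For one variable, Proposition \ref{prop:ly} reduces to classical properties of the Bessel function $K_\nu$, used by Grosswald \cite{gr76}. The mass of the chaos on the circle has a Fr\'echet law \cite{re20}, which is self-decomposable by \cite{bosi13}. As far as we know, infinite divisibility and unimodality were not known for the chaos of the planar free field.

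\section{Proof of Theorem \ref{thm:main}}\label{se:main}

We use the following facts from \cite[Chapters 6 and 7]{ssv12}. The triple $(b,a,\rho)$ in \eqref{eq:cbf} is unique. A function $F \geq 0$ is a complete Bernstein function if and only if it extends holomorphically to $\C \setminus\, ]-\infty,0]$ with $\Im F \geq 0$ on the upper half-plane. These functions form a convex cone which is closed under pointwise limits. If $b=0$, then $e^{-F}$ is the Laplace transform of a nonnegative infinitely divisible variable.

It is easier to work first with exponential interactions in place of quadratic ones. Fix $\alpha \in \R^k$ and numbers $J_{ij} \geq 0$, $i \neq j$. For $p,q \in \C^k$ whose entries have positive real parts, let
\begin{equation}\label{eq:Z}
Z(p,q) = \int_{\R^k} \exp\Big(\alpha \cdot x - \sum_{i \neq j} J_{ij}e^{x_j-x_i} - \sum_i p_i e^{-x_i} - \sum_i q_i e^{x_i}\Big) \d x .
\end{equation}
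Let $Z_l(p,q)$ be the same integral with an extra factor $e^{x_l}$. Both are holomorphic in $(p,q)$. The dot denotes the bilinear product, without conjugation.

Let $W$ be a symmetric matrix with nonnegative entries and zero diagonal. We write $I^W$ and $I^W_l$ for $Z$ and $Z_l$ when $\alpha=0$ and $J=W$. For $\beta \in \R^k$ put $H=\operatorname{diag}(\beta)-W$, and let $\mathcal{B}$ be the set of $\beta$ for which $H$ is positive definite. On $\mathcal{B}$ the matrix $H^{-1}$ has nonnegative entries, by the Perron--Frobenius theorem and the Neumann series. Define a positive measure by
$$
m_W(\mathrm{d}\beta) = \ind_{\mathcal{B}}(\beta)\, e^{-\sum_i \beta_i}\, \frac{\mathrm{d}\beta}{\det H}.
$$

\begin{lem}\label{lem:stz}
If $P \in \C^k$ and $\Re P_i>0$ for all $i$, then
\begin{align*}
I^W(P,\bar P) &= \int e^{-\bar P \cdot H^{-1}P}\, m_W(\mathrm{d}\beta), \\
I^W_l(P,\bar P) &= \int (H^{-1}P)_l\, e^{-\bar P \cdot H^{-1}P}\, m_W(\mathrm{d}\beta).
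\end{align*}
\end{lem}

\begin{proof}
First let $p,q \in\, ]0,\infty[^k$. For $x \in \R^k$ put $v_i=e^{x_i}$ and
$$
\beta_i = e^{-x_i}\Big(p_i+\sum_j W_{ij}e^{x_j}\Big), \qquad \text{so that } Hv=p .
$$
For $y \in \R^k$ we have
$$
y \cdot Hy = \sum_i \frac{p_i}{v_i}\,y_i^2 + \sum_{i<j} W_{ij}v_iv_j\Big(\frac{y_i}{v_i}-\frac{y_j}{v_j}\Big)^2,
$$
so $\beta \in \mathcal{B}$. Conversely, if $\beta \in \mathcal{B}$ then $H^{-1}p$ has positive entries. Thus $x \mapsto \beta$ is a bijection from $\R^k$ onto $\mathcal{B}$. Since $\partial \beta_i/\partial x_j=-v_i^{-1}H_{ij}v_j$, the absolute value of its Jacobian is $\det H$. The exponent in \eqref{eq:Z} equals $-\sum_i\beta_i - q \cdot H^{-1}p$. Therefore
\begin{equation}\label{eq:stz}
\begin{split}
I^W(p,q) &= \int e^{-q \cdot H^{-1}p} \d m_W, \\
I_l^W(p,q) &= \int (H^{-1}p)_l\, e^{-q \cdot H^{-1}p} \d m_W .
\end{split}
\end{equation}

Now put $u=\Re P$ and consider $p=u+y$, $q=u-y$ for complex $y$ with $|\Re y_i|<u_i$. We have $q \cdot H^{-1}p = u \cdot H^{-1}u - y \cdot H^{-1}y$. The matrix $H^{-1}$ is positive definite and has nonnegative entries. So if $|\Re y_i| \leq \theta u_i$ for all $i$, with $\theta<1$, then
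$$
\Re (y \cdot H^{-1}y) \leq (\Re y) \cdot H^{-1}(\Re y) \leq \theta^2\, u \cdot H^{-1}u .
$$
Locally uniformly in $y$, the integrands in \eqref{eq:stz} are thus dominated by constant multiples of those for the real pair $(u,(1-\theta^2)u)$. Hence both sides of \eqref{eq:stz} are holomorphic in $y$. They agree for real $y$, so they agree at $y=i\Im P$.
\end{proof}

The next proposition is the core of the paper. We write $|p|$ for the vector $(|p_i|)_i$.

\begin{prop}\label{prop:ly}
If all entries of $p$ and $q$ have positive real parts, then
$$
|Z(p,q)| \geq Z(|p|,|q|) > 0 .
$$
Moreover, $Z_l(p,q)/Z(p,q)$ is a linear combination with nonnegative coefficients of $p_1,\dots,p_k,\bar q_1,\dots,\bar q_k$.
\end{prop}

\begin{proof}
Write $|Z(p,q)|^2=Z(p,q)Z(\bar p,\bar q)$ as an integral over $(x,x')$, and substitute $x=s+y$, $x'=s-y$. The interaction terms add up to $\sum_{i \neq j}W_{ij}e^{y_j-y_i}$, where
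$$
W_{ij}=W_{ij}(s)=J_{ij}e^{s_j-s_i}+J_{ji}e^{s_i-s_j}
$$
is symmetric and nonnegative. The terms at site $i$ add up to $P_ie^{-y_i}+\bar P_ie^{y_i}$, where
$$
P_i=P_i(s)=p_ie^{-s_i}+\bar q_ie^{s_i}, \qquad \Re P_i>0 .
$$
We integrate over $y$ by Lemma \ref{lem:stz} and get
\begin{equation}\label{eq:square}
|Z(p,q)|^2 = 2^k\int_{\R^k} e^{2\alpha \cdot s}\int e^{-\bar P \cdot H^{-1}P}\, m_{W(s)}(\mathrm{d}\beta) \d s .
\end{equation}
The number $\bar P \cdot H^{-1}P$ is real. Since $H^{-1}$ has nonnegative entries, it is at most $P^* \cdot H^{-1}P^*$, where $P_i^*=|p_i|e^{-s_i}+|q_i|e^{s_i}$. Comparing with \eqref{eq:square} for the pair $(|p|,|q|)$ proves the first claim.

The same computation with the factor $e^{x_l}=e^{s_l}e^{y_l}$ gives
$$
Z_l(p,q)\overline{Z(p,q)} = 2^k\int_{\R^k} e^{2\alpha \cdot s+s_l}\int \sum_j (H^{-1})_{lj}\big(p_je^{-s_j}+\bar q_je^{s_j}\big)\, e^{-\bar P \cdot H^{-1}P} \d m_{W(s)} \d s .
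$$
The coefficients of $p_j$ and $\bar q_j$ are integrals of nonnegative functions. They are finite, as one sees by comparing with the same formula for $(\Re p,\Re q)$ and using $\bar P \cdot H^{-1}P \geq \Re P \cdot H^{-1}\Re P$. Dividing by $|Z(p,q)|^2$ completes the proof.
\end{proof}

\begin{prop}\label{prop:pick}
Let $p,q \in\, ]0,\infty[^k$ and $f \in [0,\infty[^k$. Then
$$
F(t)= t\,\frac{Z_l(p,q+tf)}{Z(p,q+tf)}
$$
is a complete Bernstein function.
\end{prop}

\begin{proof}
For $t>0$, translating all the variables $x_i$ by $\frac12\log t$ shows that
$$
F(t) = \sqrt t\;\frac{Z_l}{Z}\Big(\sqrt t\,p,\ \frac{q}{\sqrt t}+\sqrt t\,f\Big).
$$
For $t \in \C \setminus\, ]-\infty,0]$, both $\sqrt t$ and $1/\sqrt t$ have positive real parts. By Proposition \ref{prop:ly}, the right hand side is therefore holomorphic in the slit plane. By the same proposition, the quotient is a nonnegative combination of $\sqrt t$, of $\overline{1/\sqrt t}=\sqrt t/|t|$ and of $\overline{\sqrt t}$. Hence $F(t)=A(t)\,t+B(t)\,|t|$ with $A(t),B(t) \geq 0$. In particular $\Im F(t) \geq 0$ when $\Im t>0$.
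\end{proof}

Call a random vector an \emph{exponential field} if its density is proportional to the integrand in \eqref{eq:Z} for some $p,q \in\, ]0,\infty[^k$.

\begin{lem}\label{lem:series}
Every discrete free field is a limit in law of subvectors of exponential fields.
\end{lem}

\begin{proof}
Replace each edge $\{i,j\}$ with $c_{ij}>0$ by a path of $m$ edges. Give each new edge $\{u,u'\}$ of this path the weight $\exp(-mc_{ij}\cosh(x_u-x_{u'}))$, where still $x_0=0$. The product of the weights is integrable because the graph is connected. It has the form of the integrand in \eqref{eq:Z}, except that some $p_u$ and $q_u$ vanish. Adding $\varepsilon$ to all of them and letting $\varepsilon \to 0$, we see that the corresponding law is a limit of exponential fields.

Integrate out the new vertices. The remaining density is proportional to $\prod g_{ij,m}(x_i-x_j)$, where $g_{ij,m}$ is the $m$-fold convolution of the probability density proportional to $e^{-mc_{ij}\cosh y}$. By the central limit theorem, $g_{ij,m}$ converges weakly as $m \to \infty$ to the centered Gaussian density of variance $1/c_{ij}$. These densities are even and log-concave, so the convergence is also pointwise and bounded. Apply Scheff\'e's lemma to the factors in a spanning tree and bounded convergence to the others. The product then converges in $L^1$ to a multiple of the free field density.
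\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}.]
We first prove (a) and (b) for the measure $\sum_i e^{x_i}\delta_i$ on $\{1,\dots,k\}$, where $x$ is an exponential field. Its Laplace transform at $z$ is $Z(p,q+z)/Z(p,q)$. Proposition \ref{prop:ly} gives
$$
|Z(p,q+z)| \geq Z(p,|q+z|) \geq Z(p,q+|z|),
$$
which is (a). With $f_\theta=f+\theta(g-f)$, the function in (b) equals
$$
\int_0^1 \sum_l (g_l-f_l)\; t\,\frac{Z_l}{Z}\big(p,\,q+f_0+tf_\theta\big) \d\theta ,
$$
which is a complete Bernstein function by Proposition \ref{prop:pick}.

Both properties pass to subvectors and to limits in law. By Lemma \ref{lem:series}, they hold when $x$ is a discrete free field. They then hold for $\sum_i e^{x_i}\sigma_i$, because $|\sigma_i(z)| \leq \sigma_i(|z|)$. Taking another limit, they hold for $M$ when the test functions are continuous.

A bounded Borel function $h$ is a limit of continuous functions $h_n$ in $L^1$ of the finite measure $A \mapsto \E[M(A)/(1+M(T))]$. One can take $h_n \geq 0$ if $h \geq 0$, and $M(|h_n-h|) \to 0$ in probability. Approximating $\Re z$, $\Im z$, $f_0$, $f$ and $g-f$ in this way proves (a) and (b).

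For (c), let $\psi_f(t)=-\log\E e^{-tM(f)}$. By (b), $(\psi_f(ct)-\psi_f(t))/(c-1)$ is a complete Bernstein function for each $c>1$. Letting $c \to 1$, we obtain
$$
t\psi_f'(t) = b+a_ft+\int \frac{t}{t+\lambda}\,U_f(\mathrm{d}\lambda).
$$
Here $b=0$ since $\psi_f(0+)$ is finite, and integration gives \eqref{eq:thorin}. By Fubini's theorem, \eqref{eq:thorin} can be written as
\begin{equation}\label{eq:counting}
\psi_f(t) = a_ft+\int_0^\infty \frac{t}{t+\lambda}\,\frac{N_f(\lambda)}{\lambda}\d\lambda .
\end{equation}
If $f \leq g$, then $\psi_g-\psi_f$ is a complete Bernstein function vanishing at $0$. This gives the convolution factor. Uniqueness in \eqref{eq:cbf} and right continuity give $N_f \leq N_g$.
\end{proof}

We close the section with a converse. It is analogous to the characterization of infinitely divisible Gaussian squares by Eisenbaum and Kaspi \cite{eika06}.

\begin{prop}\label{prop:converse}
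Let $X$ be a nondegenerate centered Gaussian vector. If the measure $\sum_i e^{\gamma X_i}\delta_i$ satisfies (b) for every $\gamma>0$, then $X$ is a discrete free field.
\end{prop}

\begin{proof}
Let $L$ be the inverse of the covariance matrix. For $w \in\, ]0,\infty[^k$, Laplace's method gives
$$
\lim_{\gamma \to 0} -\gamma^2\log\E\exp\Big(-\gamma^{-2}\sum_i w_ie^{\gamma X_i}\Big) = \min_x\Big(\tfrac12\, x \cdot Lx+\sum_i w_ie^{x_i}\Big) =: S(w).
$$
The minimizer $x(w)$ solves $Lx+D\ind=0$ with $D=\operatorname{diag}(w_ie^{x_i})$, and $\partial_lS=e^{x_l(w)}$.

Take $g=f+\varepsilon\ind_{\{l\}}$ in (b) and let $\gamma \to 0$. Then divide by $\varepsilon$ and let $\varepsilon \to 0$. We find that $t \mapsto te^{x_l(w+tf)}$ is a complete Bernstein function for all $f \geq 0$. Such a function is nondecreasing, and its quotient by $t$ is nonincreasing. Thus $x_l$ is nonincreasing in each $w_j$. Letting $w \to 0$ and renaming $f$, we also see that $\log t+x_l(tw)$ is nondecreasing in $t$.

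Since $\partial x_l/\partial\log w_j=-((L+D)^{-1}D)_{lj}$, the matrix $(L+D)^{-1}D$ has nonnegative entries and row sums at most $1$. Any positive diagonal $D$ occurs: take $x=-L^{-1}D\ind$ and $w_i=D_{ii}e^{-x_i}$. For $D=\delta^{-1}\mathrm{Id}$ the matrix is $\mathrm{Id}-\delta L+O(\delta^2)$. So $L$ has nonpositive off-diagonal entries and nonnegative row sums, which is the claim.
\end{proof}

\section{Proof of Theorem \ref{thm:small}}

Write $U=U_f$ and $N=N_f$. Since $Y \geq a_f$ almost surely, the hypothesis gives $a_f=0$ and $U \neq 0$. In particular $\psi(t) \to \infty$, so $\Prob(Y=0)=0$. With $w=w(\lambda)=t/(t+\lambda) \in\, ]0,1[$ we have
\begin{equation}\label{eq:derivatives}
t\psi'(t)=\int w \d U, \qquad V(t)=\int w^2 \d U .
\end{equation}

We first need to know that $U$ has infinite mass. For this we use Ehrhard's inequality \cite{eh83} in the manner of Paouris and Valettas \cite{pava18}. It implies that for a convex function $F$ of a Gaussian vector, $y \mapsto \Phi^{-1}(\Prob(F \leq y))$ is concave, where $\Phi$ is the standard normal distribution function.

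\begin{lem}\label{lem:lognormal}
There is $c>0$ such that $\psi(t) \geq c\log^2t$ for large $t$. Consequently $V(t)$ increases to $\infty$. If $\psi(t)=O(\log^2t)$, then $V(t) \geq c'\log t$ for large $t$, with $c'>0$.
\end{lem}

\begin{proof}
The variable $Y$ is a limit in law of sums $Y_n=\sum_i m_ie^{x_i}$ with $x$ Gaussian and $m_i \geq 0$, and $\log Y_n$ is convex in $x$. Choose continuity points $y_1<y_2$ of the law of $\log Y$ such that
$$
0<\Prob(\log Y \leq y_1)<\Prob(\log Y \leq y_2)<1 .
$$
The concave functions $\Phi^{-1}(\Prob(\log Y_n \leq y))$ converge at $y_1$ and $y_2$ to distinct finite limits. Hence $\Prob(\log Y<y) \leq \Phi(C+cy)$ for $y<y_1$. The bound $\E e^{-tY} \leq \Prob(Y \leq t^{-1/2})+e^{-\sqrt t}$ now gives the first claim.

If $U$ were finite, \eqref{eq:thorin} would give $\psi(t)=O(\log t)$. So $U$ is infinite, and $V(t)$ increases to $\infty$ by \eqref{eq:derivatives}.

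Finally, suppose $\psi(t)=O(\log^2t)$. Then $N(\lambda) \leq \psi(\lambda)/\log2=O(\log^2\lambda)$. Splitting the integral \eqref{eq:counting} at $1$ and $t^2$ gives $\psi(t) \leq C+2N(t^2)\log t$. Thus $N(t) \geq c\log t$ for large $t$, with a new $c>0$, and $V(t) \geq N(t)/4$.
\end{proof}

The rest is the saddle point method. Formula \eqref{eq:thorin} supplies the bound away from the saddle point.

\begin{proof}[Proof of Theorem \ref{thm:small}.]
By \eqref{eq:thorin}, $|\E e^{iuY}| \leq (1+u^2/\lambda^2)^{-N(\lambda)/2}$ for every $\lambda$. Since $N$ is unbounded, $Y$ has a smooth density. It is unimodal by \cite{ya78}.

The function $\psi'$ decreases strictly to $0$, so $t(x)$ exists for small $x$ and tends to $\infty$ as $x \to 0$. Put $V=V(t)$. Laplace inversion along the line $t(1+iu)$, $u \in \R$, gives
\begin{equation}\label{eq:inversion}
\begin{split}
p(x) &= \frac{te^{tx-\psi(t)}}{2\pi}\int_\R\chi(u)\d u, \\
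\Prob(Y \leq x) &= \frac{e^{tx-\psi(t)}}{2\pi}\int_\R\frac{\chi(u)}{1+iu}\d u,
\end{split}
\end{equation}
where, by \eqref{eq:thorin}, \eqref{eq:derivatives} and $\psi'(t)=x$,
$$
\chi(u)=\exp\int\big(iuw-\log(1+iuw)\big)\d U .
$$
Concavity of the logarithm gives $\log(1+u^2w^2) \geq w^2\log(1+u^2)$. Hence
$$
|\chi(u)| \leq (1+u^2)^{-V/2}.
$$
The region $|u|>V^{-1/3}$ therefore contributes $O(e^{-cV^{1/3}})$ to both integrals in \eqref{eq:inversion}.

For real $y$ we have $iy-\log(1+iy)=-y^2/2+iy^3/3+R$ with $|R| \leq y^4/4$. Put $\kappa=\int w^3\d U$, so that $0 \leq \kappa \leq V$. For $|u| \leq V^{-1/3}$ we obtain
\begin{gather*}
\chi(u)=e^{-Vu^2/2}\Big(1+\frac{i\kappa u^3}{3}+O(Vu^4+V^2u^6)\Big), \\
\frac1{1+iu}=1-iu+O(u^2).
\end{gather*}
The odd terms integrate to zero, so both integrals equal $\sqrt{2\pi/V}\,(1+O(1/V))$. This proves the two formulas. The last assertion follows from Lemma \ref{lem:lognormal}, since $tx \geq V(t)$ by \eqref{eq:derivatives}, and so $t \geq 1/x$ for small $x$.
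\end{proof}

\section{Applications to cascades and to logarithmically correlated chaos}\label{se:applications}

The class of free field chaoses is closed under limits in law. It is also closed under multiplication by a continuous $f \geq 0$ and hence, by the approximation used in Section \ref{se:main}, by a bounded Borel $f \geq 0$.

Consider first a cascade with i.i.d. lognormal weights. The centered logarithms of the products of the weights along the branches form a discrete free field on the tree, with the root as vertex $0$. So the cascade measure is a free field chaos. Taking $T$ to be a point, the same holds for any limit in law of the deterministically renormalized total mass, such as the critical limit of \cite{aish14}. Nikula \cite{ni13} showed that these fixed points of the smoothing transform satisfy $\psi(t)=O(\log^2t)$ and have positive small deviation probabilities. Theorem \ref{thm:small} therefore applies with relative error $O(1/\log(1/x))$.

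We turn to the measure \eqref{eq:chaos}. Let $T \subset \R^d$ be compact. Let $X$ have covariance $K(x,y)=-\log|x-y|+g(x,y)$ on a neighborhood of $T$, with $g$ continuous. Let $\sigma \neq 0$ be a measure on $T$ with
\begin{equation}\label{eq:frostman}
\sigma(B(x,r)) \leq Cr^{a} \quad \text{for all } x \text{ and } r, \quad \text{for some } a>\gamma^2/2 .
\end{equation}
Define $\tilde M_n$ by \eqref{eq:chaos}, with $X$ smoothly mollified at scale $1/n$. The covariances $K_n$ of the mollified fields satisfy
\begin{equation}\label{eq:approx}
\begin{gathered}
\sup_n\sup_{x,y \in T}\big|K_n(x,y)+\log(|x-y| \vee n^{-1})\big|<\infty, \\
K_n \to K \text{ uniformly on } \{|x-y| \geq \delta\} \text{ for each } \delta>0 .
\end{gathered}
\end{equation}
We use these standard facts \cite{ka85,bepo}. There is $q \in\, ]1,2]$ such that $\tilde M_n(f) \to M(f)$ in $L^q$ for all bounded Borel $f$. The limit $M$ has no atoms. Finally, Kahane's convexity inequality says that the expectation of a convex function of the mass increases when the covariance increases pointwise.

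The next statement is a version of Kahane's uniqueness argument; compare \cite{jusa17}.

\begin{prop}\label{prop:criterion}
Suppose that for each $n$ there are a discrete free field and a Borel map from $T$ to its index set, such that the covariances $K_n$ of the resulting piecewise constant fields satisfy \eqref{eq:approx}. Then $M$ is a free field chaos.
\end{prop}

\begin{proof}
Define $M_n$ by \eqref{eq:chaos} with the piecewise constant field. It has the form $\sum_i e^{x_i}\sigma_i$ with $x$ a discrete free field. It suffices to prove that $\E e^{-M_n(f)}-\E e^{-\tilde M_n(f)} \to 0$ for continuous $f \geq 0$.

Let $(M_n',M_n'')$ be the pair $(M_n,\tilde M_n)$ in either order, with covariances $K'_n$ and $K''_n$. Let $R_\delta(x)=C\prod_{i=1}^d(1-|x_i|/2\delta)_+$, which is a covariance function. By \eqref{eq:approx}, we can fix $C$ so that for all $\eta,\delta>0$ and all large $n$,
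$$
K_n'(x,y) \leq K_n''(x,y)+\eta+R_\delta(x-y).
$$
Let $\ell_\eta$ and $e_\delta(x)$ be the mean one exponentials of $\gamma$ times independent Gaussian fields with covariances $\eta$ and $R_\delta$. Kahane's inequality gives
\begin{align*}
\E e^{-M_n'(f)} &\leq \E e^{-\ell_\eta M_n''(fe_\delta)} \\
&\leq \E e^{-M_n''(f)}+\sigma(f)\,\E|\ell_\eta-1|+\E\big|M_n''(f(e_\delta-1))\big| .
\end{align*}
Given $M_n''$, the variable $M_n''(f(e_\delta-1))$ has second moment at most $C\sum_QM_n''(Q)^2$, where $Q$ runs over a grid of cubes of side $\delta$. So the last term is at most
$$
C\Big(\sum_Q\E M_n''(Q)^q\Big)^{1/q} \leq C'\Big(\sum_Q\E\tilde M_n(Q)^q\Big)^{1/q},
$$
again by Kahane's inequality. As $n \to \infty$ the last sum tends to $\sum_Q\E M(Q)^q$. This tends to $0$ with $\delta$ by dominated convergence, since $M$ has no atoms. Letting $\eta \to 0$ finishes the proof.
\end{proof}

\begin{thm}\label{thm:chaos}
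The following measures are free field chaoses.
\begin{enumerate}
\item[(i)] The chaos of the Dirichlet free field in a bounded simply connected domain $D \subset \R^2$, for any $\sigma$ satisfying \eqref{eq:frostman} on a compact subset of $D$.
\item[(ii)] The Liouville measure of this field, on all of $D$ if $0<\gamma<2$, and on any compact subset of $D$ if $\gamma=2$.
\item[(iii)] The $\star$-scale invariant chaos on the line with covariance
$$
K(x,y)=\int_1^\infty e^{-\lambda|x-y|}\,\frac{\mathrm{d}\lambda}{\lambda},
$$
for any compactly supported $\sigma$ satisfying \eqref{eq:frostman}.
\end{enumerate}
In each case Theorems \ref{thm:main} and \ref{thm:small} apply to the mass of every Borel set which is charged with positive probability.
\end{thm}

\begin{proof}
(i) Take the discrete free field on the points of $n^{-1}\Z^2$ at distance more than $1/n$ from the complement of $D$. Normalize its covariance to be $\pi/2$ times the Green function of simple random walk $S$, and send each point of $T$ to a nearest vertex. This Green function equals
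$$
\E_x\,\mathfrak a(n(S_\tau-y))-\mathfrak a(n(x-y)),
$$
where $\tau$ is the exit time and $\mathfrak a(v)=\frac2\pi\log|v|+c+o(1)$ is the potential kernel. Together with the convergence of the exit distribution, this gives \eqref{eq:approx}; see \cite[Lecture 1]{bi20}.

(ii) For $\gamma<2$, let $\sigma$ be Lebesgue measure weighted by the conformal radius to the power $\gamma^2/2$, and exhaust $D$ by compact sets. The critical measure is a limit in probability of constant multiples of the subcritical ones \cite{aps19}.

(iii) On $\Z$ put $K_n(i,j)=\int_1^ne^{-\lambda|i-j|/n}\d\lambda/\lambda$, and use the map $x \mapsto \lfloor nx\rfloor$. Then \eqref{eq:approx} holds. With $w=1-\cos\theta$, the spectral density of $K_n$ is
$$
S(w)=\int_1^n\frac{\sinh(\lambda/n)}{w+\cosh(\lambda/n)-1}\,\frac{\mathrm{d}\lambda}{\lambda}.
$$
This function extends to the slit plane and has negative imaginary part on the upper half-plane. So $1/S$ has the form \eqref{eq:cbf}, with $b=1/S(0)>0$. Both $w$ and
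$$
\frac{w}{w+\lambda}=1-\sum_{j \geq 0}\frac{\lambda\cos^j\theta}{(1+\lambda)^{j+1}}
$$
equal $1$ minus the characteristic function of a symmetric law on $\Z$. Hence $K_n$ is the Green function of a symmetric continuous time random walk killed at rate $b$. Its restriction to a finite set is the Green function of the walk watched on that set, so it is the covariance of a discrete free field.

It remains to check that $\Prob(M(A) \leq x)>0$ for all $x>0$. In each case the Cameron--Martin space contains a function $h$ which is strictly positive on $D$, or on the line. The law of $M(e^{-\gamma rh}\ind_A)$ is equivalent to that of $M(A)$, and this variable tends to $0$ almost surely as $r \to \infty$.
\end{proof}

Our last result gives the leading order of the quantities in Theorem \ref{thm:small}. Let
$$
\mathcal E=\inf_\nu\iint K \d\nu\d\nu ,
$$
where $\nu$ runs over probability measures with bounded density with respect to $\sigma$. If $K \geq 0$, then $0<\mathcal E<\infty$. The first part of the theorem needs no free field structure. It holds in every dimension, and it covers the subcritical chaos studied in \cite{ni13}.

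\begin{thm}\label{thm:constant}
Assume \eqref{eq:frostman} and that $K \geq 0$ on $T \times T$. Put $Y=M(T)$ and $\kappa=1/(\gamma^2\mathcal E)$. Then
$$
\psi(t) \sim \frac\kappa2\log^2t, \qquad -\log\Prob(Y \leq x) \sim \frac\kappa2\log^2\frac1x .
$$
If moreover $M$ is a free field chaos, then
$$
N_1(t) \sim V(t) \sim \kappa\log t, \qquad \frac{x\,p(x)}{\Prob(Y \leq x)} \sim \kappa\log\frac1x .
$$
\end{thm}

We will use the theorem of Chen \cite{ch23} that $\lambda \mapsto \lambda^{-1}\log\E e^{\lambda F}$ is convex on $\R$ when $F$ is a convex function of a Gaussian vector with finite exponential moments. Liu and Xie \cite{lixi26} have applied it to moments of chaos. If $Z$ is the mass of a mollified chaos and $\E Z=1$, then comparing the points $\lambda=-s,1,q$ gives
\begin{equation}\label{eq:chen}
\log\E Z^{-s} \leq \frac{s(s+1)}{q(q-1)}\log\E Z^q, \qquad s>0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:constant}.]
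Let $\xi$ be the element of least variance in the closure of the convex set $\{X(\nu)\}$, with $\nu$ as above. Then $\E\xi^2=\mathcal E$ and $\E[\xi X(\nu)] \geq \mathcal E$ for all $\nu$. So $\E[\xi X(x)] \geq \mathcal E$ for $\sigma$-almost every $x$. The measure with density $e^{-r\xi-r^2\mathcal E/2}$ has relative entropy $r^2\mathcal E/2$, and under it the mean of $Y$ is at most $e^{-\gamma r\mathcal E}\sigma(T)$. Jensen's inequality with $r=\log t/(\gamma\mathcal E)$ gives
$$
\psi(t) \leq \tfrac\kappa2\log^2t+\sigma(T).
$$

For the opposite bound, fix $\nu=\rho\sigma$ and a small $\eta>0$. Take a grid of mesh $\delta$ and remove the $\eta\delta$-neighborhoods of its hyperplanes. Averaging over translations, we can choose the grid so that the removed set has $\nu$-measure at most $2d\eta$. Let $A_i$ be the remaining pieces of positive measure, and put
$$
\pi_i=\frac{\nu(A_i)}{\sum_j\nu(A_j)}, \qquad Z_i=\frac{M(\rho\ind_{A_i})}{\nu(A_i)}, \qquad k_{ij}=\sup_{A_i \times A_j}K .
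$$
Then $Y \geq c\sum_i\pi_iZ_i \geq c\prod_iZ_i^{\pi_i}$.

Mollify the field, and interpolate linearly between its covariance and that of independent copies on the sets $A_i$. By Gaussian integration by parts, the derivative of $\log\E\prod_iZ_i^{-s\pi_i}$ along the interpolation is at most
$$
\frac{\gamma^2s^2}2\sum_{i \neq j}\pi_i\pi_j(k_{ij}+o(1)),
$$
where $o(1)$ vanishes with the mollification scale. At the independent end we apply \eqref{eq:chen} to each factor, using $\E Z_i^q \leq C\pi_i^{-q}$. Removing the mollification by Fatou's lemma, we obtain
$$
\limsup_{s \to \infty}\frac{\log\E Y^{-s}}{s^2} \leq \frac{\gamma^2}2\sum_{i \neq j}\pi_i\pi_jk_{ij}+C\sum_i\pi_i^2\log\frac C{\pi_i}.
$$
Let $\delta \to 0$. The last sum tends to $0$ because $\max_i\pi_i \to 0$. For $x \in A_i$ and $y \in A_j$ with $i \neq j$, we have $k_{ij} \leq K(x,y)+C_\eta$, and $k_{ij} \leq K(x,y)+o(1)$ if $|x-y| \geq \sqrt\delta$. Since $K \geq 0$, the upper limit of the first sum is at most $(1-2d\eta)^{-2}\iint K\d\nu\d\nu$. As $\eta$ and $\nu$ are arbitrary,
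$$
\log\E Y^{-s} \leq (1+o(1))\,s^2/(2\kappa).
$$
Now $e^{-tY} \leq (s/tY)^s$, and the choice $s=\kappa\log t$ gives $\psi(t) \geq (\frac\kappa2-o(1))\log^2t$. The asymptotics of the probability follow from
$$
\E e^{-tY}-e^{-tx} \leq \Prob(Y \leq x) \leq e\,\E e^{-Y/x}, \qquad t=x^{-1}\log^3(1/x).
$$

Suppose now that $M$ is a free field chaos, and write $N=N_1$. By \eqref{eq:derivatives}, $\psi(e^c)$ is convex in $c$. Its asymptotics may therefore be differentiated, which gives $t\psi'(t) \sim \kappa\log t$. In particular $N(t) \leq 2t\psi'(t)=O(\log t)$. Integrating by parts in \eqref{eq:derivatives},
$$
t\psi'(t)=\int_0^\infty\frac{N(ty)}{(1+y)^2}\d y, \qquad V(t)=\int_0^\infty\frac{2N(ty)}{(1+y)^3}\d y .
$$
Evaluate the first identity at $te^{\pm\sqrt{\log t}}$ and use the monotonicity of $N$. This gives $N(t) \sim \kappa\log t$, and the second identity then gives $V(t) \sim \kappa\log t$. Finally, if $\psi'(t)=x$ then $tx \sim \kappa\log t \sim \kappa\log(1/x)$, and $x\,p(x)/\Prob(Y \leq x) \sim tx$ by Theorem \ref{thm:small}.
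\end{proof}

\end{document}
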